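\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[A KLS theorem for the whole spectrum]{\bf A KLS theorem for the whole spectrum of log-concave probability measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Eigenvalues; Diffusion operator; Log-concave probability measure; KLS conjecture; Laplace transform; Multiway isoperimetry.}
\subjclass[2020]{60J60, 35P15, 52A23, 39B62.}

\begin{abstract}
Let $\mu$ be a log-concave probability measure on $\R^n$, let $\lambda_k$ be the $k$-th eigenvalue of its diffusion operator and let $\Lambda$ be its logarithmic Laplace transform. We determine every $\lambda_k$ up to a power of $\log k$, independently of the dimension: $\sqrt{\lambda_k}$ is comparable to the largest $s$ for which the set $\{\nabla\Lambda(z):|z|\le s\}$ can be covered by $k$ balls of radius $1/s$. The case $k=1$ is the recently proved Kannan--Lov\'asz--Simonovits conjecture, which is an input of the proof. With a precision of the same kind, $\lambda_k$ is attained by a marginal of dimension $2k$, and the $k$-th isoperimetric constant is attained by convex polyhedra with $k+2$ facets.
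\end{abstract}

\maketitle

\section{Introduction}

To a probability measure $\mu$ on $\R^n$ with density $e^{-V}$ corresponds the diffusion operator
$$
\LL_\mu f=\Delta f-\nabla V\cdot\nabla f ,
$$
with Neumann conditions when the support has a boundary. Let $0=\lambda_0(\mu)\le\lambda_1(\mu)\le\lambda_2(\mu)\le\cdots$ be the eigenvalues of $-\LL_\mu$, in the sense of the min-max principle. They are the relaxation rates of the underlying Markov process, and for the uniform measure on a convex body they are the usual Neumann eigenvalues. Can they be read from simple statistics of $\mu$? Can this be done with an error that does not grow with the dimension? Throughout the paper $\mu$ is log-concave, which means that $V:\R^n\to(-\infty,+\infty]$ is convex, and $c,C$ denote positive universal constants whose values may change from line to line.

For the spectral gap $\lambda_1$, Kannan, Lov\'asz and Simonovits \cite{KLS} conjectured that it is enough to know the variances of the linear functions. Bobkov \cite{Bob} proved this for spherically symmetric measures, and Bonnefont, Joulin and Ma \cite{BJM} then located the gap of such measures within a factor $n/(n-1)$. The general case was settled in October 2026 by Bizeul, Klartag and Lehec \cite{BKL}, on the basis of a criterion of Song and Zhang; see also \cite{BK} for an explicit constant.

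\begin{thm}[KLS theorem \cite{BKL}]\label{thm:KLS}
Every log-concave probability measure $\mu$ on $\R^n$ satisfies
$$
\frac{c}{\|\Cov\mu\|_{op}}\le\lambda_1(\mu)\le\frac1{\|\Cov\mu\|_{op}} .
$$
\end{thm}

Much less is known about the rest of the spectrum. Weyl's law is asymptotic. The phase space estimates of Fefferman and Phong \cite{Fe}, and those of Funano \cite{Fu} for convex domains, involve constants which depend on $n$. The lower bounds obtained by contraction \cite{EM18} or by intertwining \cite{BJ} need a positivity assumption on a curvature term. In the general log-concave case, Liu \cite{Liu} proved that $\lambda_k\le Ck^2\lambda_1$, improving on Funano and Shioya \cite{FS}; sharp constants for small $k$ on convex domains are given in \cite{TZ}. Together with Theorem~\ref{thm:KLS}, this locates $\lambda_k$ within a factor $Ck^2$, which to our knowledge is the best dimension-free precision available. The covariance matrix alone cannot give more, as one sees by comparing the uniform and the exponential distributions on the line.

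We show that the linear functions still carry the information, provided that one looks at their exponential moments. Set
$$
\Lambda(z):=\log\int e^{z\cdot x}\,\mu(dx),\qquad \mu_z(dx):=e^{z\cdot x-\Lambda(z)}\mu(dx),
$$
the tilted measure $\mu_z$ being defined for $z$ in $\dom\Lambda:=\{\Lambda<+\infty\}$. Its barycenter is $\nabla\Lambda(z)$. Hence
$$
\ZZ_s:=\{\nabla\Lambda(z): z\in\dom\Lambda,\ |z|\le s\}
$$
is the set of positions to which a constant force of size at most $s$ can bring the barycenter of $\mu$. We define
$$
s_k(\mu):=\sup\{s>0:\ \ZZ_s\text{ can be covered by $k$ Euclidean balls of radius }1/s\}.
$$
The condition between the braces is monotone in $s$, and $0<s_k(\mu)<+\infty$. Our main result is the following.

\begin{thm}[The spectrum from the Laplace transform]\label{thm:main}
For every log-concave probability measure $\mu$ on $\R^n$ and every $k\ge1$,
$$
\frac{c\,s_k(\mu)^2}{\min\{n^2,\log^2(2k)\}}\ \le\ \lambda_k(\mu)\ \le\ C\min\{n^2,\log^3(2k)\}\,s_k(\mu)^2 .
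$$
\end{thm}

Thus a single formula gives the whole spectrum. In fixed dimension it does so up to a constant, uniformly in $k$ and $\mu$, and in arbitrary dimension it does so up to a power of $\log k$. We will see that the factor $n^2$ in the upper bound is optimal, and that $\log^3$ cannot be replaced by $\log^a$ with $a<2$.

The KLS theorem can also be expressed by saying that the spectral gap is already seen on a marginal of bounded dimension. This extends as well. Denote by $\mu_F$ the image of $\mu$ under the orthogonal projection onto a linear subspace $F$.

\begin{thm}[Reduction to a marginal]\label{thm:marginal}
For every log-concave probability measure $\mu$ on $\R^n$ and every $k\ge1$, there is a subspace $F$ of dimension at most $2k$ such that
$$
\lambda_k(\mu)\le\lambda_k(\mu_F)\le C\log^3(2k)\,\lambda_k(\mu).
$$
\end{thm}

Finally, in its original form the KLS conjecture asserts that half-spaces solve the isoperimetric problem up to a constant. Theorem~\ref{thm:poly} below is the counterpart for $k+1$ disjoint sets, with convex polyhedra in place of half-spaces.

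Two limitations should be stated. Theorem~\ref{thm:KLS} is used in the proofs, so we do not obtain a new proof of the case $k=1$. Moreover we do not know whether the logarithms can be removed from the lower bound of Theorem~\ref{thm:main}, or from Theorems~\ref{thm:marginal} and \ref{thm:poly}.

The heart of the paper is the lower bound on $\lambda_k$, which has two ingredients. The first is a higher order version of E.~Milman's principle \cite{EM09} that concentration implies a spectral gap: $\lambda_k$ is large as soon as all the perturbations $e^\psi\mu$, with $\psi$ slowly varying, are close to mixtures of $k$ fixed concentrated measures. The second is a decomposition of these perturbations into localized tilts of $\mu$. The idea of describing a Gibbs measure by linear tilts comes from the theory of nonlinear large deviations \cite{CD,El}, where it rests on a complexity assumption on $\psi$. Here $\psi$ is an arbitrary Lipschitz function, and the complexity bound is supplied by the KLS theorem and by the covering of $\ZZ_s$. The use of tilts and of the volume of images of $\nabla\Lambda$ in convex geometry goes back to \cite{Kl,KM}.

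The paper is organized as follows. Section~\ref{sect:prelim} collects the known results that we need. Theorems~\ref{thm:main} and \ref{thm:marginal} are proved in Section~\ref{sect:proof} and illustrated in Section~\ref{sect:ex}. Section~\ref{sect:beyond} deals with isoperimetry.

\section{Preliminaries}\label{sect:prelim}

\subsection{Eigenvalues and semigroup}
We set
$$
\lambda_k(\mu):=\inf_{E}\ \max_{f\in E\setminus\{0\}}\frac{\int|\nabla f|^2d\mu}{\int f^2d\mu},
$$
where $E$ runs over the $(k+1)$-dimensional subspaces of $L^2(\mu)$ made of bounded Lipschitz functions or, equivalently, of functions in $\mathcal C_0^\infty(\R^n)$. The spectral subspace of $-\LL_\mu$ associated to $[0,\lambda]$ has dimension at most $k$ if $\lambda<\lambda_k(\mu)$, and at least $k+1$ if $\lambda>\lambda_k(\mu)$. Lifting test functions gives $\lambda_k(\mu)\le\lambda_k(\mu_F)$. Multiplying them by $e^{z\cdot x/2}$ gives
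\begin{equation}\label{eq:tilt}
\sqrt{\lambda_k(\mu)}\le\sqrt{\lambda_k(\mu_z)}+|z|/2 .
\end{equation}

We call $\mu$ \emph{smooth} if $V$ is finite and smooth on $\R^n$, with bounded Hessian. The convolution $\mu^{(\vep)}$ of $\mu$ with the centered Gaussian law of covariance $\vep I$ is log-concave and smooth. Its logarithmic Laplace transform is $\Lambda(z)+\vep|z|^2/2$, and a fixed test space in $\mathcal C_0^\infty(\R^n)$ shows that
\begin{equation}\label{eq:usc}
\lambda_k(\mu)\ge\limsup_{\vep\to0}\lambda_k(\mu^{(\vep)}).
\end{equation}
When $\mu$ is smooth, the semigroup $P_t=e^{t\LL_\mu}$ satisfies the Bakry--\'Emery gradient bound and Wang's Harnack inequality \cite{BGL,Wa}: for $f$ of finite energy and $g\ge0$,
\begin{equation}\label{eq:harnack}
|\nabla P_tf|\le P_t|\nabla f|,\qquad (P_tg)^2(x)\le e^{|x-y|^2/2t}\,P_t(g^2)(y).
\end{equation}

\subsection{Log-concave measures}
We write $\alpha(g)$ for $\int g\,d\alpha$, $b_\alpha$ for the barycenter of $\alpha$, $H(\alpha|\eta)$ for the relative entropy, and $W_1$ for the Kantorovich distance. Let $\eta$ be log-concave with $\Cov\eta\le\sigma^2I$. A Poincar\'e inequality implies exponential concentration \cite{GM}, so Theorem~\ref{thm:KLS} gives, for every $1$-Lipschitz $g$,
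\begin{equation}\label{eq:conc}
\int e^{c|g-\eta(g)|/\sigma}d\eta\le2 .
\end{equation}
By the inequality $\alpha(u)\le H(\alpha|\eta)+\log\eta(e^u)$ and Kantorovich duality, every probability measure $\alpha$ then satisfies
\begin{equation}\label{eq:transport}
W_1(\alpha,\eta)\le C\sigma\,(1+H(\alpha|\eta)).
\end{equation}

Next, a log-concave probability density $p$ on $\R^d$ with barycenter $b$ and covariance $\Sigma$ satisfies
\begin{equation}\label{eq:density}
p(b)\ge\frac{(2\pi e)^{-d/2}}{\sqrt{\det\Sigma}},\qquad \sup p\le e^d\,p(b),\qquad \sup p\le\frac{C^d}{\sqrt{\det\Sigma}} .
\end{equation}
The first inequality follows from Jensen's inequality $\log p(b)\ge\int p\log p$, because Gaussian laws maximize the entropy. The second is due to Fradelizi \cite{Fr}. The third is the slicing theorem of Klartag and Lehec \cite{KL}.

\subsection{Tilts}
We abbreviate $b_z:=\nabla\Lambda(z)$. Each $\mu_z$ is log-concave and so has an exponential moment. Therefore $\dom\Lambda$ is open, and by Fatou's lemma $\Lambda$ blows up at its boundary. It follows that if $\ZZ_s$ is bounded, then $\dom\Lambda$ contains the closed ball of radius $s$, and in particular $e^{s|x|/2}$ is $\mu$-integrable. In this case, for every $y\in\R^n$ there is $z$ such that
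\begin{equation}\label{eq:kkt}
|z|\le s\qquad\text{and}\qquad z\cdot(y-b_z)=s\,|y-b_z| .
\end{equation}
Indeed, this is the first order condition at a maximizer of $z\cdot y-\Lambda(z)$ on the ball.

\section{Preparation and proof of Theorems \ref{thm:main} and \ref{thm:marginal}}\label{sect:proof}

The dimension-free estimates are obtained in three stages:
\begin{itemize}
\item[$\circ$] we reduce lower bounds on $\lambda_k$ to a property of the Lipschitz perturbations of $\mu$;
\item[$\circ$] we prove this property when the tilts have few large variances and few distinct barycenters;
\item[$\circ$] when one of these conditions fails, we build $k+1$ test functions of few variables.
\end{itemize}
The estimates involving $n$ are simpler and are treated afterwards.

\subsection{From Lipschitz perturbations to eigenvalues}
When $e^\psi$ is integrable, we write $\mu^\psi:=e^\psi\mu/\mu(e^\psi)$.

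\begin{lem}[Spectral criterion]\label{lem:criterion}
Let $\mu$ be smooth and let $\pi_1,\dots,\pi_k$ be log-concave probability measures with $\Cov\pi_j\le R^2I$. Assume that for every $R^{-1}$-Lipschitz $\psi$ with $\mu(e^\psi)<+\infty$, there is a coupling $(X,X')$ of $\mu^\psi$ and of a convex combination of the $\pi_j$ such that $\mathbb P(|X-X'|>R)\le1/100$. Then $\lambda_k(\mu)\ge c/R^2$.
\end{lem}

\begin{proof}
By scaling, it is enough to show that $\lambda_k(\mu)\ge1$ when $R$ is a small universal constant. Assume the contrary. Then the spectral subspace $E$ associated to $[0,1]$ has dimension at least $k+1$.

We first claim that for $f\in E$ with $\mu(f^2)=1$, there is a $4$-Lipschitz function $\psi$ such that
\begin{equation}\label{eq:majorant}
q:=f^2+|\nabla f|^2\le e^\psi,\qquad \mu(e^\psi)\le2e^3 .
\end{equation}
We use an analogue of Peetre's maximal function \cite{Pe}. For each integer $t\ge1$, write $f=P_tf_t$ with $f_t\in E$ and set $q_t:=f_t^2+|\nabla f_t|^2$. Since $\mu(q_t)\le2e^{2t}$, the function $G:=\sum_{t\ge1}e^{-3t}P_tq_t$ satisfies $\mu(G)\le2$. By \eqref{eq:harnack},
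$$
q(x)\le e^{|x-y|^2/2t}P_tq_t(y)\le e^{|x-y|^2/2t+3t}G(y).
$$
The choice $t=\lfloor|x-y|\rfloor+1$ gives $q(x)\le e^{3+4|x-y|}G(y)$. Hence the function defined by $e^{\psi(y)}:=\sup_xq(x)e^{-4|x-y|}$ is finite and $4$-Lipschitz, and $q\le e^\psi\le e^3G$. This proves the claim.

Since $R$ is small, \eqref{eq:majorant} and \eqref{eq:conc} show that the elements of $E$ are $\pi_j$-integrable. So we may choose $f\in E$ with $\mu(f^2)=1$ and $\pi_j(f)=0$ for all $j$. Let $\psi$ be as in \eqref{eq:majorant} and set $g:=fe^{-\psi/2}$. This function is bounded by $1$ and is $3$-Lipschitz. From $\pi_j(ge^{\psi/2})=0$ and \eqref{eq:conc} we get
$$
|\pi_j(g)|\le\int\big|e^{(\psi-\pi_j(\psi))/2}-1\big|\,d\pi_j\le CR,
$$
and then $\pi_j(|g|)\le CR$, by \eqref{eq:conc} again. Finally, the coupling yields
$$
\frac1{2e^3}\le\frac1{\mu(e^\psi)}=\mu^\psi(g^2)\le\mu^\psi(|g|)\le CR+3R+\frac1{100}.
$$
As $2e^3<41$, this is impossible for small $R$.
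\end{proof}

\subsection{Measures with few large variances}
Let $\eta$ be log-concave and let $\sigma_1^2\ge\dots\ge\sigma_n^2$ be the eigenvalues of its covariance matrix. For $\sigma>0$, the quantity
$$
D_\sigma(\eta):=\sum_{i:\ \sigma_i>\sigma}\log\frac{e\sigma_i}{\sigma}
$$
is a logarithmic volume of $\eta$ at scale $\sigma$. We denote by $P$ the orthogonal projection onto the span of the eigenvectors with $\sigma_i>\sigma$, and we set $P^\perp:=I-P$. The rank of $P$ is at most $D_\sigma(\eta)$. The \emph{localization} of $\eta$ at scale $\sigma$ is the log-concave probability measure
$$
\widehat\eta(dx):=Z^{-1}\exp\Big(-\frac{|P(x-b_\eta)|^2}{2\sigma^2}\Big)\,\eta(dx).
$$
Given $\ell\ge1$, we measure the spread of a probability measure $\alpha$ by
$$
\rho(\alpha,y):=\sup_Q\int|Q(x-y)|\,\alpha(dx),\qquad\rho(\alpha):=\rho(\alpha,b_\alpha),
$$
where $Q$ runs over the orthogonal projections of rank at most $\ell$. The map $\alpha\mapsto\rho(\alpha,y)$ is convex. Projections of rank one give $|b_\alpha-y|\le\rho(\alpha,y)$, so that
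\begin{equation}\label{eq:rho}
\tfrac12\,\rho(\alpha)\le\rho(\alpha,y)\le\rho(\alpha)+|b_\alpha-y| .
\end{equation}

\begin{lem}[Localization]\label{lem:loc}
Assume that $D_\sigma(\eta)\le\ell$, with $\ell\ge1$, and write $b=b_\eta$. Then for every unit vector $\theta$,
\begin{equation}\label{eq:loc1}
\widehat\eta\le e^\ell\eta,\qquad\int|P(x-b)|^2d\widehat\eta\le2\sigma^2\ell,\qquad\int(\theta\cdot(x-b))^2d\widehat\eta\le C\sigma^2\ell^2 .
\end{equation}
Moreover, for every probability measure $\alpha$ and every orthogonal projection $Q$ of rank at most $\ell$,
\begin{align}
W_1(\alpha,\widehat\eta)&\le\rho(\alpha,b)+C\sigma(\ell+H(\alpha|\eta)),\label{eq:loc2}\\
\int|QP^\perp(x-b)|\,d\alpha&\le C\sigma(\ell+H(\alpha|\eta)).\label{eq:loc3}
\end{align}
\end{lem}

\begin{proof}
Let $d$ be the rank of $P$. Then $Z=(2\pi\sigma^2)^{d/2}p(Pb)$, where $p$ is the density of the image of $\eta$ under $P$, convolved with the Gaussian law of covariance $\sigma^2I$ on the range of $P$. The first inequality of \eqref{eq:density} gives
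$$
-\log Z\le\frac12\sum_{i\le d}\log\big(e(1+\sigma_i^2/\sigma^2)\big)\le D_\sigma(\eta)\le\ell .
$$
This proves the first assertion of \eqref{eq:loc1}. The second follows from
$$
0\le H(\widehat\eta|\eta)=-\log Z-\frac1{2\sigma^2}\int|P(x-b)|^2d\widehat\eta .
$$
The image of $\eta$ under $P^\perp$ has covariance at most $\sigma^2I$, so \eqref{eq:conc} and \eqref{eq:transport} apply to it. In particular,
\begin{equation}\label{eq:tail}
\widehat\eta\big(|\theta\cdot P^\perp(x-b)|\ge t\big)\le2e^{\ell-ct/\sigma},\qquad t>0 .
\end{equation}
Together with the second assertion, this implies the third one.

By \eqref{eq:transport} and $H(\widehat\eta|\eta)\le\ell$, the images of $\alpha$ and $\widehat\eta$ under $P^\perp$ are at distance at most $C\sigma(\ell+H(\alpha|\eta))$ for $W_1$. Extend an optimal coupling of these images to a coupling $(X,X')$ of $\alpha$ and $\widehat\eta$. Since $d\le\ell$, we have $\E|P(X-X')|\le\rho(\alpha,b)+\sigma\sqrt{2\ell}$, and \eqref{eq:loc2} follows. Lastly, $|QP^\perp(x-b)|$ is a $1$-Lipschitz function of $P^\perp x$ whose mean under $\eta$ is at most $\sigma\sqrt\ell$. Hence \eqref{eq:loc3} follows from \eqref{eq:transport}.
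\end{proof}

\subsection{The lower bound}
We come to the main step of the paper.

\begin{prop}\label{prop:lower}
Let $\sigma>0$ and $\ell\ge\max\{1,\log k\}$. Assume that
\begin{itemize}
\item[(A)] $\ZZ_{1/\sigma}$ can be covered by $k$ balls of radius $\sigma\ell$;
\item[(B)] $D_\sigma(\mu_z)\le\ell$ whenever $|z|\le1/\sigma$.
\end{itemize}
Then $\lambda_k(\mu)\ge c/(\sigma\ell)^2$.
\end{prop}

\begin{proof}
Passing from $\mu$ to $\mu^{(\vep)}$ adds $\vep z$ to $b_z$ and $\vep I$ to $\Cov\mu_z$. Hence for $\vep\le\sigma^2$, the measure $\mu^{(\vep)}$ satisfies (A) and (B) with $2\sigma$ in place of $\sigma$. By \eqref{eq:usc} and scaling, we may thus assume that $\mu$ is smooth and that $\sigma=1$.

Using (A), choose $z_1,\dots,z_k$ in the unit ball so that every point of $\ZZ_1$ is within $2\ell$ of some $b_{z_j}$. Set $\eta_j:=\mu_{z_j}$. Let $\psi$ be $\delta$-Lipschitz, where $\delta\le1/4$ is a universal constant to be fixed, and set $\nu:=\mu^\psi$. This measure has a finite first moment. We are going to prove that
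\begin{equation}\label{eq:goal}
W_1(\nu,\pi)\le C\ell\quad\text{for some convex combination $\pi$ of }\widehat\eta_1,\dots,\widehat\eta_k .
\end{equation}
In view of \eqref{eq:loc1} and Markov's inequality, Lemma~\ref{lem:criterion} then applies with $R=C\ell$ and gives the result. Below, a \emph{piece} is a probability measure bounded by a multiple of $\nu$.

\smallskip
\emph{Step 1: a piece with small spread is close to a tilt.} We claim that if $\delta$ is small enough, then for every piece $\alpha$ there is an index $j$ such that
\begin{equation}\label{eq:step1}
H(\alpha|\eta_j)+|b_\alpha-b_{z_j}|\le C\big(\ell+H(\alpha|\nu)+\delta\rho(\alpha)\big).
\end{equation}
Let $z$ be given by \eqref{eq:kkt} with $y=b_\alpha$ and $s=1$. Write $\eta:=\mu_z$, $h:=H(\alpha|\eta)$ and $r:=|b_\alpha-b_z|$. Both $h$ and $r$ are finite. We estimate $H(\alpha|\mu)-H(\widehat\eta|\mu)$ in two ways. Taking $\eta$ as the reference measure and using \eqref{eq:loc1},
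$$
H(\alpha|\mu)-H(\widehat\eta|\mu)=h-H(\widehat\eta|\eta)+z\cdot(b_\alpha-b_{\widehat\eta})\ge h+r-C\ell .
$$
Taking $\nu$ as the reference measure and using \eqref{eq:loc2} and \eqref{eq:rho},
\begin{align*}
H(\alpha|\mu)-H(\widehat\eta|\mu)&=H(\alpha|\nu)-H(\widehat\eta|\nu)+\alpha(\psi)-\widehat\eta(\psi)\\
&\le H(\alpha|\nu)+\delta\big(\rho(\alpha)+r+C\ell+Ch\big).
\end{align*}
For small $\delta$ we deduce that $h+r\le C(\ell+H(\alpha|\nu)+\delta\rho(\alpha))$. Now pick $j$ with $|b_z-b_{z_j}|\le2\ell$, so that $|b_\alpha-b_{z_j}|\le r+2\ell$. By convexity, $\Lambda(z)\ge\Lambda(z_j)+(z-z_j)\cdot b_{z_j}$. Therefore
$$
H(\alpha|\eta_j)=h+(z-z_j)\cdot b_\alpha-\Lambda(z)+\Lambda(z_j)\le h+2|b_\alpha-b_{z_j}| ,
$$
and \eqref{eq:step1} follows.

\smallskip
\emph{Step 2: the spread can be reduced at a small entropy cost.} Let $\kappa\in(0,1)$, and denote by $C_\kappa$ constants depending only on $\kappa$. We claim that every piece $\alpha$ is a countable mixture $\sum_wq_w\alpha_w$ of pieces such that
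\begin{align}
\sum_wq_wH(\alpha_w|\nu)&\le H(\alpha|\nu)+C_\kappa\ell,\label{eq:step2a}\\
\sum_wq_w\,\rho(\alpha_w)&\le C(\kappa+\delta)\rho(\alpha)+CH(\alpha|\nu)+C_\kappa\ell.\label{eq:step2b}
\end{align}
Write $\rho=\rho(\alpha)$, which is positive. Let $j$ be given by Step 1 and let $P$ be the projection attached to $\eta_j$. Choose a maximal $\kappa\rho$-separated subset $S$ of the range of $P$. For $X$ with law $\alpha$, let $W$ be a point of $S$ nearest to $P(X-b_\alpha)$, so that $|P(X-b_\alpha)-W|\le\kappa\rho$. Let $q_w:=\mathbb P(W=w)$ and let $\alpha_w$ be the law of $X$ given $W=w$.

The integer $M:=\lfloor|P(X-b_\alpha)|/\rho\rfloor+2$ has mean at most $3$, hence Shannon entropy at most $3$. Moreover $|W|\le M\rho$, and by a volume comparison $S$ has at most $(1+2M/\kappa)^\ell$ points of norm at most $M\rho$. By Jensen's inequality, the Shannon entropy of $W$ thus satisfies
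$$
\mathcal H(W)\le3+\ell\log(1+6/\kappa)\le C_\kappa\ell .
$$
For any reference measure $\xi$ we have
\begin{equation}\label{eq:chain}
\sum_wq_wH(\alpha_w|\xi)=H(\alpha|\xi)+\mathcal H(W),
\end{equation}
and the choice $\xi=\nu$ gives \eqref{eq:step2a}. Next set $y_w:=Pb_\alpha+w+P^\perp b_{z_j}$, so that
$$
x-y_w=\big(P(x-b_\alpha)-w\big)+P^\perp(x-b_{z_j}).
$$
By \eqref{eq:rho} and \eqref{eq:loc3},
$$
\rho(\alpha_w)\le2\rho(\alpha_w,y_w)\le2\kappa\rho+C\big(\ell+H(\alpha_w|\eta_j)\big).
$$
Averaging over $w$, and using \eqref{eq:chain} with $\xi=\eta_j$ and then \eqref{eq:step1}, we obtain \eqref{eq:step2b}.

\smallskip
\emph{Step 3: self-improvement.} Consider the decompositions $\nu=\sum_ip_i\nu_i$ into at most $k$ pieces. Let $R_*$ be the infimum of $\sum_ip_i\rho(\nu_i)$ over all of them. It is finite, being at most $\rho(\nu)$. Since $\nu_i\le\nu/p_i$, each such decomposition satisfies
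\begin{equation}\label{eq:info}
\sum_ip_iH(\nu_i|\nu)\le\log k\le\ell .
\end{equation}
Fix one of them, with $\sum_ip_i\rho(\nu_i)=R$, and apply Step 2 to each $\nu_i$. We get a countable decomposition $\nu=\sum_ar_a\alpha_a$ such that
$$
\sum_ar_aH(\alpha_a|\nu)\le C_\kappa\ell,\qquad\sum_ar_a\rho(\alpha_a)\le C(\kappa+\delta)R+C_\kappa\ell .
$$
By Step 1 and \eqref{eq:rho}, each $\alpha_a$ has an index $j(a)$ for which
$$
\rho(\alpha_a,b_{z_{j(a)}})\le C\big(\ell+H(\alpha_a|\nu)+\rho(\alpha_a)\big).
$$
Merge the pieces that have the same index. This produces again a decomposition of $\nu$ into at most $k$ pieces. By \eqref{eq:rho} and the convexity of $\rho(\cdot,y)$,
$$
R_*\le2\sum_ar_a\,\rho(\alpha_a,b_{z_{j(a)}})\le C(\kappa+\delta)R+C_\kappa\ell .
$$
The constant $C$ depends neither on $\kappa$ nor on $\delta$. We fix these two parameters so that $C(\kappa+\delta)\le1/2$ and let $R$ decrease to $R_*$. This gives $R_*\le C\ell$.

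\smallskip
To conclude, take a decomposition into at most $k$ pieces with $\sum_ip_i\rho(\nu_i)\le C\ell$. By Step 1, \eqref{eq:loc2} and \eqref{eq:rho}, each $\nu_i$ has an index $j(i)$ such that
$$
W_1(\nu_i,\widehat\eta_{j(i)})\le C\big(\ell+H(\nu_i|\nu)+\rho(\nu_i)\big).
$$
Averaging and using \eqref{eq:info}, we obtain \eqref{eq:goal} with $\pi=\sum_ip_i\widehat\eta_{j(i)}$.
\end{proof}

Assumption (B) can itself be deduced from a covering, at a finer scale.

\begin{lem}\label{lem:volume}
There is a universal $K\ge2$ with the following property. If $\ZZ_s$ can be covered by $k$ balls of radius $1/s$, then $D_{K/s}(\mu_z)\le\log k$ whenever $|z|\le s/2$.
\end{lem}

\begin{proof}
Let $P$ be the projection attached to $\mu_z$ at scale $K/s$. We may assume that its range $U$ has dimension $d\ge1$. Let $T$ be the restriction of $(\Cov\mu_z)^{1/2}$ to $U$. If $X$ has law $\mu_z$, then $Y:=T^{-1}P(X-b_z)$ is centered and log-concave, with identity covariance. Its logarithmic Laplace transform
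$$
\Lambda_Y(\zeta)=\Lambda(z+T^{-1}\zeta)-\Lambda(z)-b_z\cdot T^{-1}\zeta
$$
is finite on the unit ball of $U$, because $|T^{-1}\zeta|\le s/2$ there.

For $|\zeta|=1$, the variable $\zeta\cdot Y$ is centered and its density is bounded by $C$, so $\E(\zeta\cdot Y)_+^2\ge c$. Since $e^t\ge1+t+t_+^2/2$, we get $\Lambda_Y\ge c_0$ on the unit sphere, with $c_0>0$ universal. If $y\in U$ and $|y|<c_0$, the function $\zeta\cdot y-\Lambda_Y(\zeta)$ vanishes at the origin and is negative on the sphere. So it has a critical point in the ball, at which $P\nabla\Lambda(z+T^{-1}\zeta)=Pb_z+Ty$.

Thus $P\ZZ_s$ contains an open ellipsoid with semi-axes $c_0\sigma_1,\dots,c_0\sigma_d$. Comparing volumes gives $\prod_{i\le d}(c_0\sigma_is)\le k$, and it suffices to take $K\ge e/c_0$.
\end{proof}

\subsection{The upper bound}
Our test functions come from a doubling argument. With Section~\ref{sect:beyond} in mind we also record its isoperimetric form. Recall that the boundary measure of a Borel set $A$ is $\mu^+(A):=\liminf_{\vep\to0}(\mu(A^\vep)-\mu(A))/\vep$, where $A^\vep$ is the $\vep$-neighborhood of $A$.

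\begin{lem}[Doubling]\label{lem:doubling}
Let $s,w>0$, $M\ge1$ and $z\in\dom\Lambda$ with $|z|\le s$. Let $\varphi$ be a $1$-Lipschitz function such that $0<\mu_z(\varphi>0)\le e^M\mu_z(\varphi>w)$. Set $\varphi_u(x):=\min\{\varphi(x),(z\cdot x-u)/s\}$. Then for some $u\in\R$:
\begin{itemize}
\item[(i)] there is a bounded Lipschitz function of $\varphi_u$, vanishing outside $\{\varphi>0\}$, whose Rayleigh quotient for $\mu$ is at most $C(s+M/w)^2$;
\item[(ii)] there is $t>0$ such that $A=\{\varphi_u>t\}$ has positive measure and $\mu^+(A)\le(s+M/w)\mu(A)$.
\end{itemize}
\end{lem}

\begin{proof}
By Fubini's theorem, $\int_\R\mu(\varphi_u>t)\,e^udu=e^{\Lambda(z)-st}\mu_z(\varphi>t)$. Comparing $t=0$ and $t=w$, we find $u$ such that the non-increasing function $G(t):=\mu(\varphi_u>t)$ satisfies $0<G(0)\le e^{M+sw}G(w)$.

Divide $[0,w]$ into $N=\lceil M+sw\rceil$ equal intervals. On one of them, say $[t,t']$, we have $G(t)\le eG(t')$. The function $\min\{1,N(\varphi_u-t)_+/w\}$ then has Rayleigh quotient at most $eN^2/w^2$, which is (i). Since $\int_0^w(-\log G)'\,dt\le M+sw$, there is also a point $t\in(0,w)$ where $G$ is differentiable and $-G'(t)\le(s+M/w)G(t)$. This gives (ii), because $\{\varphi_u>t\}^\vep\subset\{\varphi_u>t-\vep\}$.
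\end{proof}

From now on we set $m:=\lceil\log_2(2k+2)\rceil$, which is of order $\log(2k)$.

\begin{prop}\label{prop:upper}
There is a universal $L\ge1$ such that the following holds. Let $\sigma>0$ and assume that at least one of these two conditions is satisfied:
\begin{itemize}
\item[(a)] $D_\sigma(\mu_z)>m$ for some $z\in\dom\Lambda$ with $|z|\le1/\sigma$;
\item[(b)] $\ZZ_{1/\sigma}$ cannot be covered by $k$ balls of radius $L\sigma m$.
\end{itemize}
Then $\lambda_k(\mu_F)\le Cm/\sigma^2$ for some subspace $F$ of dimension at most $2k$.
\end{prop}

\begin{proof}
\emph{First case: (a) holds.} Let $\sigma_i^2$ be the ordered eigenvalues of $\Cov\mu_z$, and let $d$ be the first index for which $\sum_{i\le d}\log(e\sigma_i/\sigma)\ge\log(2k)$. Each of these terms exceeds $1$, so $d\le\lceil\log(2k)\rceil\le\min\{k,m\}$. Let $U$ be the span of the first $d$ eigenvectors and let $p$ be the density of $(\mu_z)_U$. By \eqref{eq:density},
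$$
2k\sup p\le(C/\sigma)^d .
$$
We now follow Kr\"oger's plane wave argument \cite{Kr}. Let $0<\lambda<\lambda_k((\mu_z)_U)$ and let $\Pi$ be the spectral projection associated to $[0,\lambda]$ in $L^2(p)$. Its rank is at most $k$. Set $e_\xi(x):=e^{i\xi\cdot x}$. Plancherel's formula, applied to an orthonormal basis of the range of $\Pi$, gives
$$
\int_U\|\Pi e_\xi\|^2d\xi\le(2\pi)^dk\sup p .
$$
Take $\xi$ Gaussian, centered, with covariance $\tau I$, where $\tau:=2\pi(2k\sup p)^{2/d}$. Then $\E\|\Pi e_\xi\|^2\le1/2$. The energy of $e_\xi$ equals $|\xi|^2$ and is at least $\lambda(1-\|\Pi e_\xi\|^2)$. Taking expectations, $\lambda\le2d\tau\le Cm/\sigma^2$.

Finally let $F:=U+\R z$, whose dimension is at most $k+1\le2k$. Since $z\in F$, the tilt of $\mu_F$ by $z$ is $(\mu_z)_F$, and $\lambda_k((\mu_z)_F)\le\lambda_k((\mu_z)_U)$. We conclude by applying \eqref{eq:tilt} to $\mu_F$.

\smallskip
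\emph{Second case: (b) holds and (a) fails.} Set $w:=L\sigma m/4$. A greedy choice provides $z_0=0,z_1,\dots,z_k$ in $\dom\Lambda$, of norm at most $1/\sigma$, whose barycenters $b_{z_j}$ are at mutual distances larger than $4w$. Define
$$
\theta_{ij}:=\frac{b_{z_i}-b_{z_j}}{|b_{z_i}-b_{z_j}|},\qquad\varphi_j(x):=2w-\max_{i\ne j}\theta_{ij}\cdot(x-b_{z_j}).
$$
The functions $\varphi_j$ are $1$-Lipschitz and the sets $\{\varphi_j>0\}$ are pairwise disjoint. Apply Lemma~\ref{lem:loc} to $\eta=\mu_{z_j}$ with $\ell=m$. By \eqref{eq:loc1} and \eqref{eq:tail},
$$
\widehat\eta(\varphi_j\le w)\le\widehat\eta\big(|P(x-b_{z_j})|\ge w/2\big)+2k\,e^{m-cw/2\sigma}\le\frac{8\sigma^2m}{w^2}+2k\,e^{m-cw/2\sigma}\le\frac12 ,
$$
provided that $L$ is large enough. Therefore
\begin{equation}\label{eq:smallball}
\mu_{z_j}(\varphi_j>w)\ge e^{-m-1}.
\end{equation}
Lemma~\ref{lem:doubling}, with $s=1/\sigma$ and $M=m+1$, now provides $k+1$ functions which live on disjoint sets and have Rayleigh quotients at most $C/\sigma^2$. They depend only on the projection of $x$ onto the span $F$ of the $2k$ vectors $z_j$ and $b_{z_j}-b_0$, $1\le j\le k$. Hence $\lambda_k(\mu_F)\le C/\sigma^2$.
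\end{proof}

\subsection{Estimates in fixed dimension}

\begin{lem}\label{lem:fixed}
We have $c\,s_k(\mu)^2/n^2\le\lambda_k(\mu)\le Cn^2s_k(\mu)^2$.
\end{lem}

\begin{proof}
Let $s>s_k(\mu)$. Then $\ZZ_s$ contains $k+1$ points at mutual distances larger than $1/s$. Let $b=b_z$ be one of them and let $p$ be the density of $\mu_z$. By log-concavity and \eqref{eq:density}, we have $p((x+b)/2)\ge e^{-n/2}p(x)$ for all $x$. So doubling the radius of a ball centered at $b$ multiplies its $\mu_z$-measure by at most $2^ne^{n/2}\le e^{2n}$. Apply Lemma~\ref{lem:doubling} with $\varphi(x)=1/(2s)-|x-b|$, $w=1/(4s)$ and $M=2n$. We get $k+1$ functions living on disjoint balls, and $\lambda_k(\mu)\le Cn^2s^2$.

For the lower bound, by scaling and \eqref{eq:usc}, it is enough to prove that $\lambda_k(\mu)\ge c/n^2$ when $\mu$ is smooth and $\ZZ_1$ is covered by $k$ balls of radius $2$. We apply Lemma~\ref{lem:criterion} with $R=1000n$, taking for $\pi_j$ the uniform measures on these balls. Let $\psi$ be $R^{-1}$-Lipschitz and let $X$ have law $\mu^\psi$.

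Set $t:=1600n$. Let $J(x)$ be the minimizer of $y\mapsto V(y)+|x-y|^2/2t$, and let $T(x):=x-J(x)=t\nabla V(J(x))$. The differential of $T$ is $I-(I+t\nabla^2V(J))^{-1}$, so $T$ is Lipschitz and $\operatorname{div}T\le n$. Moreover $T\cdot\nabla V\ge|T|^2/t$, by monotonicity of $\nabla V$. An integration by parts gives
$$
\frac1t\,\E|T(X)|^2\le\E\big(\operatorname{div}T+T\cdot\nabla\psi\big)(X)\le n+\frac t{2R^2}+\frac1{2t}\,\E|T(X)|^2 .
$$
Hence $Y:=J(X)$ satisfies $\E|\nabla V(Y)|^2\le2n/t+R^{-2}\le1/400$. With probability at least $99/100$ we thus have $|\nabla V(Y)|\le1/2$, and then $|X-Y|\le800n$.

On this event, let $z$ be given by \eqref{eq:kkt} with $y=Y$ and $s=1$. The second inequality of \eqref{eq:density} for $\mu_z$ and the convexity of $V$ yield
$$
|Y-b_z|=z\cdot(Y-b_z)\le n+V(Y)-V(b_z)\le n+\tfrac12|Y-b_z| .
$$
So $X$ is within $802n$ of $\ZZ_1$. Drawing $X'$ uniformly in the ball nearest to $X$ gives the required coupling.
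\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:marginal}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bounds involving $n$ are those of Lemma~\ref{lem:fixed}. Let $s<s_k(\mu)$. By Lemma~\ref{lem:volume}, the assumptions of Proposition~\ref{prop:lower} hold with $\sigma=K/s$ and $\ell=m$. Hence $\lambda_k(\mu)\ge cs^2/m^2$.

Now let $s>s_k(\mu)$ and set $\sigma:=1/(Lms)$. The set $\ZZ_{1/\sigma}$ contains $\ZZ_s$, so it cannot be covered by $k$ balls of radius $1/s=L\sigma m$. Proposition~\ref{prop:upper} gives $\lambda_k(\mu)\le Cm^3s^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:marginal}]
Let $c_1$ be the constant of Proposition~\ref{prop:lower} and define $\sigma$ by
\begin{equation}\label{eq:sigma}
\frac{c_1}{(L\sigma m)^2}=2\lambda_k(\mu).
\end{equation}
The conclusion of that proposition is false for $\ell=Lm$, so (A) or (B) fails. Consequently (a) or (b) holds, and Proposition~\ref{prop:upper} provides $F$ with $\lambda_k(\mu_F)\le Cm/\sigma^2\le Cm^3\lambda_k(\mu)$.
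\end{proof}

\section{Examples}\label{sect:ex}

\subsection{Spherically symmetric measures}
For the measures studied in \cite{Bob,BJM}, the function $\Lambda$ is radial. Denote by $\Lambda_1$ the logarithmic Laplace transform of one coordinate. For $s$ in its domain, $\ZZ_s$ is the centered ball of radius $\Lambda_1'(s)$. The number of unit balls needed to cover a ball of radius $r$ lies between $r^n$ and $\max\{1,3r\}^n$. So the whole spectrum is governed by one scalar equation.

\begin{cor}[Spherically symmetric measures]
Let $\mu$ be log-concave and spherically symmetric, and let $t_k>0$ be the solution of $t\Lambda_1'(t)=k^{1/n}$. Then $t_k/3\le s_k(\mu)\le t_k$. In particular Theorem~\ref{thm:main} holds with $t_k$ in place of $s_k(\mu)$.
\end{cor}

\subsection{Convex bodies}
Theorem~\ref{thm:main} can be used without computing $\Lambda$, since any set containing $\ZZ_s$ gives a lower bound. Here is an illustration.

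\begin{cor}[Convex bodies]
Let $\mu$ be log-concave, with covariance $\Sigma$ and with support of diameter $D$. Let $r_k$ be the smallest radius of $k$ balls covering the inertia ellipsoid $\{|\Sigma^{-1/2}x|\le1\}$. Then
$$
\lambda_k(\mu)\ge\frac c{D\,r_k\log^2(2k)} .
$$
\end{cor}

\begin{proof}
For $|z|\le s$, Jensen's inequality gives $H(\mu_z|\mu)\le z\cdot(b_z-b_0)\le sD$. Applying \eqref{eq:transport} to the images of $\mu_z$ and $\mu$ under $\Sigma^{-1/2}$, we get $|\Sigma^{-1/2}(b_z-b_0)|\le C(1+sD)$. So $\ZZ_s$ is covered by $k$ balls of radius $C(1+sD)r_k$. Since $r_k\le D$, this radius is at most $1/s$ when $s^2=c/(Dr_k)$.
\end{proof}

\subsection{The cube, and the need for a logarithm}
Let $\mu$ be uniform on $[-1,1]^n$, with $n$ large. The coordinates of $\nabla\Lambda(z)$ are $\coth z_i-1/z_i$. Hence $\ZZ_{\sqrt n}$ contains $[-0.3,0.3]^n$. A ball of radius $1/\sqrt n$ has volume at most $(C/n)^n$. Therefore $s_k(\mu)\le\sqrt n$ for $k=\lfloor(c_0n)^n\rfloor$, if $c_0$ is a small enough constant.

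On the other hand, the eigenvalues are the numbers $\pi^2|j|^2/4$ with $j\in\mathbb Z_+^n$. For $r\ge\sqrt n$, at most $(Cr/\sqrt n)^n$ of these vectors $j$ have norm at most $r$. Thus $\lambda_k(\mu)\ge cn^3$, and
$$
\frac{\lambda_k(\mu)}{s_k(\mu)^2}\ge cn^2\ge c\Big(\frac{\log k}{\log\log k}\Big)^2 .
$$
In the upper bound of Theorem~\ref{thm:main}, the factor $n^2$ is therefore optimal, and the best power of the logarithm lies between $2$ and $3$.

\section{Beyond the spectrum: multiway isoperimetry}\label{sect:beyond}

The $k$-th isoperimetric constant of $\mu$ is
$$
h_k(\mu):=\inf_{A_0,\dots,A_k}\ \max_{0\le i\le k}\frac{\mu^+(A_i)}{\mu(A_i)},
$$
the infimum being taken over the families of $k+1$ disjoint Borel sets of positive measure. For $k=1$ it is Cheeger's constant. Its links with $\lambda_k$ are studied in \cite{LOT,Mi,Liu}, where the sets are level sets of functions built from eigenfunctions and have no prescribed shape. Let $h_k^{\rm poly}(\mu)$ be the same infimum, restricted to families in which each $A_i$ is an intersection of at most $k+2$ half-spaces.

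\begin{thm}[Polyhedra are nearly optimal]\label{thm:poly}
For every log-concave probability measure $\mu$ on $\R^n$ and every $k\ge1$,
$$
h_k(\mu)\le h_k^{\rm poly}(\mu)\le C\log^2(2k)\,h_k(\mu).
$$
\end{thm}

\begin{proof}
The first inequality is obvious. The second follows from the two estimates
\begin{equation}\label{eq:two}
\sqrt{\lambda_k(\mu)}\le Ch_k(\mu),\qquad h_k^{\rm poly}(\mu)\le Cm^2\sqrt{\lambda_k(\mu)} .
\end{equation}

For the first one we adapt Ledoux's proof of Buser's inequality. It rests on the bound $\langle1_A,(I-P_t)1_A\rangle\le C\sqrt t\,\mu^+(A)$, the scalar product being that of $L^2(\mu)$; see \cite{Le}, and \cite{DM} for the non-smooth case. Let $A_0,\dots,A_k$ be disjoint, with $\mu^+(A_i)\le h\mu(A_i)$, and let $f=\sum_ia_i1_{A_i}$. If $(X_t)$ is the stationary diffusion, at most two of the increments $1_{A_i}(X_t)-1_{A_i}(X_0)$ are non-zero. Hence
$$
\langle f,(I-P_t)f\rangle=\tfrac12\,\E\big(f(X_t)-f(X_0)\big)^2\le2\sum_ia_i^2\,\langle1_{A_i},(I-P_t)1_{A_i}\rangle\le Ch\sqrt t\,\mu(f^2).
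$$
The min-max principle gives $1-e^{-t\lambda_k(\mu)}\le Ch\sqrt t$, and we take $t=1/\lambda_k(\mu)$.

For the second estimate, define $\sigma$ by \eqref{eq:sigma}. As before, one of the conditions (a) and (b) of Proposition~\ref{prop:upper} holds, and we have to show that $h_k^{\rm poly}(\mu)\le Cm/\sigma$. If (a) fails, we combine \eqref{eq:smallball} with Lemma~\ref{lem:doubling}(ii). This gives $k+1$ disjoint sets, each defined by at most $k+1$ linear inequalities, with $\mu^+(A_j)\le(C/\sigma)\mu(A_j)$.

Assume now that $\eta=\mu_z$ satisfies (a). Let $U$ be the range of the projection attached to $\eta$, and let $d$ be its dimension. By \eqref{eq:density}, the density of $\eta_U$ is at most $2^{-m}(C/\sigma)^d$. Condition $\eta_U$ on a convex set of measure at least $2^{-m}$. The resulting measure is log-concave, with density at most $(C/\sigma)^d$. By \eqref{eq:density} it has standard deviation at least $c\sigma$ in some direction, and its marginal in that direction has density at most $C/\sigma$. We cut the set into two parts of equal measure by a hyperplane orthogonal to this direction.

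Starting from $U$, repeat this for $m$ generations and take products with $U^\perp$. We obtain $2^m\ge2k+2$ disjoint open cells of $\eta$-measure $2^{-m}$. Each has the form $\{\varphi>0\}$, where $\varphi$ is the minimum of the signed distances to the $m$ hyperplanes that cut its ancestors. In a given generation, the points lying within $w$ of the hyperplane that cuts their own cell have total measure at most $Cw/\sigma$. For $w=c\sigma/m$, the union of these points over all generations has measure at most $1/4$. So at least half of the cells, and hence at least $k+1$ of them, satisfy $\eta(\varphi>0)\le2\eta(\varphi>w)$.

In each of these cells, Lemma~\ref{lem:doubling}(ii) provides a set $A$ defined by at most $m+1\le k+2$ linear inequalities, with $\mu^+(A)\le(Cm/\sigma)\mu(A)$. This proves \eqref{eq:two}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

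\bibitem{BK} K. Balasubramanian and S. Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728.

\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474.

\bibitem{Bob} S. G. Bobkov. Spectral gap and concentration for some spherically symmetric probability measures. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 1807, Springer, 2003.

\bibitem{BJ} M. Bonnefont and A. Joulin. Intertwinings, second-order Brascamp--Lieb inequalities and spectral estimates. \emph{Studia Math.} 260, 2021.

\bibitem{BJM} M. Bonnefont, A. Joulin and Y. Ma. Spectral gap for spherically symmetric log-concave probability measures, and beyond. \emph{J. Funct. Anal.} 270, 2016. arXiv:1406.4621.

\bibitem{CD} S. Chatterjee and A. Dembo. Nonlinear large deviations. \emph{Adv. Math.} 299, 2016.

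\bibitem{DM} N. De Ponti and A. Mondino. Sharp Cheeger--Buser type inequalities in ${\rm RCD}(K,\infty)$ spaces. \emph{J. Geom. Anal.} 31, 2021.

\bibitem{El} R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. \emph{Geom. Funct. Anal.} 28, 2018.

\bibitem{Fe} C. Fefferman. The uncertainty principle. \emph{Bull. Amer. Math. Soc.} 9, 1983.

\bibitem{Fr} M. Fradelizi. Sections of convex bodies through their centroid. \emph{Arch. Math.} 69, 1997.

\bibitem{Fu} K. Funano. A universal inequality for Neumann eigenvalues of the Laplacian on a convex domain in Euclidean space. arXiv:2305.04398.

\bibitem{FS} K. Funano and T. Shioya. Concentration, Ricci curvature, and eigenvalues of Laplacian. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{GM} M. Gromov and V. D. Milman. A topological application of the isoperimetric inequality. \emph{Amer. J. Math.} 105, 1983.

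\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.} 13, 1995.

\bibitem{Kl} B. Klartag. On convex perturbations with a bounded isotropic constant. \emph{Geom. Funct. Anal.} 16, 2006.

\bibitem{KL} B. Klartag and J. Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.} 35, 2025.

\bibitem{KM} B. Klartag and E. Milman. Centroid bodies and the logarithmic Laplace transform: a unified approach. \emph{J. Funct. Anal.} 262, 2012.

\bibitem{Kr} P. Kr\"oger. Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space. \emph{J. Funct. Anal.} 106, 1992.

\bibitem{Le} M. Ledoux. Spectral gap, logarithmic Sobolev constant, and geometric bounds. In \emph{Surveys in differential geometry} IX, International Press, 2004.

\bibitem{LOT} J. R. Lee, S. Oveis Gharan and L. Trevisan. Multiway spectral partitioning and higher-order Cheeger inequalities. \emph{J. ACM} 61, 2014.

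\bibitem{Liu} S. Liu. An optimal dimension-free upper bound for eigenvalue ratios. arXiv:1405.2213.

\bibitem{Mi} L. Miclo. On hyperboundedness and spectrum of Markov operators. \emph{Invent. Math.} 200, 2015.

\bibitem{EM09} E. Milman. On the role of convexity in isoperimetry, spectral gap and concentration. \emph{Invent. Math.} 177, 2009.

\bibitem{EM18} E. Milman. Spectral estimates, contractions and hypercontractivity. \emph{J. Spectr. Theory} 8, 2018.

\bibitem{Pe} J. Peetre. On spaces of Triebel--Lizorkin type. \emph{Ark. Mat.} 13, 1975.

\bibitem{TZ} Q. Tang and H. Zhang. Sharp ratios for low-index Neumann eigenvalues on convex domains. arXiv:2607.05388.

\bibitem{Wa} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.

\end{thebibliography}

\end{document}
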